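\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\g}{\mathbf{g}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RRR}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Curl}{\operatorname{curl}}
\newcommand{\Si}{\Sigma}
\newcommand{\pr}{\partial}
\newcommand{\nab}{\nabla}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The bounded $L^2$-curvature theorem for general data]{The bounded $L^2$-curvature theorem\\ for general initial data}
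\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the maximality assumption from the localised bounded $L^2$-curvature theorem. For arbitrary smooth vacuum initial data $(\Si,g,k)$, the time of existence near a point is bounded below in terms of the $L^2$-norms of $\Ric$ and $\nab k$, the $L^4$-norm of $k$, a lower volume bound and the distance to the boundary. Nothing is assumed about the mean curvature, topology or asymptotics of $\Si$. If the second fundamental form of $\pr\Si$ is bounded in $L^4$, the result is uniform up to the boundary. As a consequence, every $H^2\times H^1$ solution of the constraint equations has a development near each of its points.

The proof is an induction on scales. At each step we construct a maximal disc close to $\Si$, using only the spacetime obtained at the previous scale, and apply to it the theorem of Klainerman--Rodnianski--Szeftel.
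\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Cauchy problem of general relativity}
A \emph{vacuum spacetime} is a time-oriented Lorentzian $4$-manifold $(\MM,\g)$ with $\mathbf{Ric}=0$. The metric $g$ and second fundamental form $k$ of a spacelike hypersurface $\Si\subset\MM$ obey the \emph{constraint equations}
\begin{equation}\label{constraints}
\mathrm{R}_{scal}-|k|^2+(\tr k)^2=0,\qquad \Div k-d\tr k=0.
\end{equation}
A solution $(\Si,g,k)$ of \eqref{constraints} is called an \emph{initial data set}. It is \emph{maximal} if $\tr k=0$. Smooth data have a unique maximal globally hyperbolic development \cite{CBG}, and we ask which norms of the data bound its size from below.

\subsection{The bounded $L^2$-curvature theorem and maximal hypersurfaces}
Klainerman's bounded $L^2$-curvature conjecture asserts that local $L^2$-bounds on the curvature of $g$ and on $\nab k$ are enough, together with weaker conditions such as a lower volume bound; see the introduction of \cite{KRS}. Klainerman, Rodnianski and Szeftel \cite{KRS} proved this for asymptotically flat \emph{maximal} data. Czimek localised their theorem as follows. We write
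\[
r_{vol}(\Si,r)=\inf_{p\in\Si}\ \inf_{0<s<r}s^{-3}\,\mathrm{vol}_g B_g(p,s).
\]

\begin{theorem}[Czimek \cite{Cz3}]\label{thm:Cz}
Let $(\Si,g,k)$ be smooth maximal data on a compact manifold with boundary, and let $\Theta$ be the second fundamental form of $\pr\Si$. There are $r,T,C>0$, depending only on $\|\Ric\|_{L^2}$, $\|k\|_{L^4}$, $\|\nab k\|_{L^2}$, $\|\Theta\|_{L^4(\pr\Si)}$ and $r_{vol}(\Si,1)$, such that up to time $T$ the future domain of dependence of each ball $B_g(p,r)$ is foliated by maximal hypersurfaces $\Si_t$ with
\[
\|\R\|_{L^2(\Si_t)}+\|k_t\|_{L^4(\Si_t)}+\|\nab k_t\|_{L^2(\Si_t)}\le C,\qquad r_{vol}(\Si_t,r)\ge C^{-1}.
\]
\end{theorem}

The spacelike-characteristic theorem of Czimek and Graf \cite{CG} also starts from a maximal hypersurface. At this regularity, maximality cannot simply be arranged by a choice of gauge. To replace $\Si$ by a maximal hypersurface one needs the spacetime between the two, and its existence is what is to be proved.

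Chen and Wu \cite{CW} recently emphasised that the full conjecture concerns hypersurfaces which are neither maximal nor asymptotically flat. Using mean curvature flow, they construct a maximal foliation around an asymptotically flat hypersurface of small mean curvature. Their smallness conditions involve $\|\nab\R\|_{L^2}$, $\|\nab^2k\|_{L^2}$ and $\|\tr k\|_{L^\infty}$, which are not controlled at the regularity of the conjecture.

\subsection{The bounded $L^2$-curvature theorem for general data}
Our main result makes no assumption on $\tr k$.

\begin{theorem}[The bounded $L^2$-curvature theorem for general data]\label{thm:main}
For all $\Lambda,v>0$ there is $c=c(\Lambda,v)>0$ with the following property. Let $(\Si,g,k)$ be any smooth initial data set and let $p\in\Si$. Assume one of the following.
\begin{enumerate}
\item[(i)] {\bf Interior case.} For some $0<\rho\le1$, the ball $B=B_g(p,\rho)$ is relatively compact in $\Si\setminus\pr\Si$, we have $\mathrm{vol}_gB_g(p,s)\ge vs^3$ for $s\le\rho$, and
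\[
\|\Ric\|_{L^2(B)}+\|k\|_{L^4(B)}+\|\nab k\|_{L^2(B)}\le\Lambda.
\]
\item[(ii)] {\bf Boundary case.} $\Si$ is compact with boundary, $\rho=1$, $r_{vol}(\Si,1)\ge v$, and
\[
\|\Ric\|_{L^2(\Si)}+\|k\|_{L^4(\Si)}+\|\nab k\|_{L^2(\Si)}+\|\Theta\|_{L^4(\pr\Si)}\le\Lambda.
\]
\end{enumerate}
Let $r=c\rho$. Then the data on $B_g(p,r)$ are induced by a spacelike embedding into a smooth vacuum spacetime $\MM\simeq(-3r,3r)\times\RRR^3$, in which the domain of dependence of $B_g(p,r)$ has compact closure. The level sets $\Si_t$ of the first coordinate are complete maximal hypersurfaces, and for $|t|<3r$,
\[
r^{1/2}\|\R\|_{L^2(\Si_t)}+r^{1/4}\|k_t\|_{L^4(\Si_t)}+r^{1/2}\|\nab k_t\|_{L^2(\Si_t)}\le1,\qquad r_{vol}(\Si_t,r)\ge\tfrac14.
\]
In case {\rm(i)}, the maximal development of $\Si$ contains future and past timelike curves of length $r/2$ starting at $p$.
\end{theorem}

In particular, the time of existence is uniform on any complete $\Si$, compact or not, for which (i) holds at every point with $\rho=1$. Since $c$ does not depend on higher norms, we also obtain solutions for rough data.

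\begin{theorem}[Local existence for $H^2\times H^1$ data]\label{thm:rough}
Let $(g,k)\in H^2_{loc}\times H^1_{loc}$ solve \eqref{constraints} on an open subset of $\RRR^3$. Every point has a neighbourhood $V$ with the following property. There is a Lorentzian metric $\g$ on a cylinder $Q\subset\RRR^{1+3}$ with
\[
\g\in H^2(Q)\cap W^{1,6}(Q),\qquad \R\in L^\infty_tL^2_x(Q),\qquad \mathbf{Ric}=0\ \text{a.e.},
\]
and a spacelike embedding $V\to Q$ of class $W^{2,4}$ which induces $(g,k)$.
\end{theorem}

\begin{remark}
None of the auxiliary hypotheses of Theorem \ref{thm:main} can be omitted.
\begin{enumerate}
\item The metrics $-dt^2+(1-\lambda t)^2dx_1^2+dx_2^2+dx_3^2$ on a fixed torus have $\Ric=\nab k=0$ at $t=0$, and future life span $1/\lambda$. So a bound on $k$ itself is needed.
\item Kasner data with any given life span have arbitrarily small integral norms on a sufficiently small torus. So a volume bound is needed.
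\item The flat manifolds $\{s\le|y|\le1\}/\{\pm1\}$ with $k=0$ satisfy (ii) uniformly as $s\to0$, except for the bound on $\Theta$. A ball of radius $r>\pi s$ centred on the inner boundary is not orientable, so it is not a spacelike hypersurface of $\MM$. Thus (ii) needs some hypothesis on the boundary.
\end{enumerate}
\end{remark}

\begin{remark}
We do not prove uniqueness in Theorem \ref{thm:rough}. In Theorem \ref{thm:main} smoothness persists, but we do not extend to non-maximal data the linear higher derivative estimates which accompany Theorem \ref{thm:Cz} in \cite{Cz3}.
\end{remark}

\subsection{Overview of the proof of Theorem \ref{thm:main}}
As in \cite{Cz3}, scaling reduces the problem to data of small size $\ep$ in $H^2\times H^1$ on a ball. We then prove, by induction on the dyadic scale $r$, that each ball of radius $r$ lies in one of the spacetimes of \cite{KRS}, of size $\de\sim\ep$ after rescaling. The induction starts at a very small scale, where classical local existence applies. The step from $r/2$ to $r$ has three parts.
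\begin{enumerate}
\item {\bf A collar around $\Si$.} The spacetimes at scale $r/2$ are patched to a neighbourhood of $\Si$ with almost flat coordinates. It is thin, but its thickness is a fixed multiple of $r$.
\item {\bf A maximal disc.} A maximal disc of radius $4r$ with boundary on $\Si$ stays within $O(\de r)$ of $\Si$. It therefore fits inside the collar, where we construct it.
\item {\bf Recovery of the constant.} The data on the disc have size $O(\ep+\de^{11/10})$, so no constant accumulates from one scale to the next. We extend these data by \cite{Cz1} and evolve them by \cite{KRS}.
\end{enumerate}
Part (3) needs a comparison of the curvature on $\Si$ and on the disc, up to a superlinear error. We derive it from a bilinear estimate of \cite{KRS} by adding a cubic term to the Bel--Robinson current. This term comes from the classical normal form for the null form $\pr^\mu\phi\,\pr_\mu\psi$. Estimates from within \cite{KRS} were used earlier in \cite{CG} to control the curvature on a second maximal foliation.

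\subsection{Overview of the paper}
Section \ref{sec:prelim} states the results we quote. Section \ref{sec:slabs} concerns the spacetimes of \cite{KRS}, and Section \ref{sec:charts} contains two lemmas on coordinates. The induction is carried out in Section \ref{sec:small}. Section \ref{sec:constraints} treats the constraint equations, and Section \ref{sec:conclusion} concludes the proofs.

\section{Notations, definitions and prerequisites}\label{sec:prelim}

We write $A\les B$ or $A=O(B)$ if $|A|\le CB$ for a universal $C$. The parameters $\ep$ and $\de$ are positive and smaller than a universal constant. Let $e$ and $\eta$ be the Euclidean and Minkowski metrics, and set
\[
B_r=B(0,r)\subset\RRR^3,\quad Q(a,b)=(-a,a)\times B_b,\quad e_0=(1,0,0,0),\quad \iota_0(y)=(0,y).
\]
A \emph{cylinder} is a translate of some $Q(a,b)$. In all spacetime charts, $e_0$ is future directed. Spacetime tensors are measured by their components in the chart at hand. All charts and normals that we compare have bounded relative boosts, so these norms are equivalent.

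For a pair $(g,k)$ on $\Omega\subset\RRR^3$, let
\[
\|(g,k)\|_\Omega=\|g-e\|_{H^2(\Omega)}+\|k\|_{H^1(\Omega)},\qquad (g,k)_{p,r}(y)=\big(g(p+ry),\,rk(p+ry)\big).
\]
This rescaling preserves \eqref{constraints}. By the Sobolev embeddings,
\begin{equation}\label{scaling}
\|(g,k)_{p,r}\|_{B_{10}}\les\|(g,k)\|_{B_1}\qquad\text{if }B(p,10r)\subset B_1.
\end{equation}

Let $\iota$ be a spacelike embedding into a vacuum spacetime, with future unit normal $\nu$, induced metric $\gamma$ and second fundamental form $\kappa(X,Y)=\g(\nu,\D_XY)$. If $\mathbf\Gamma$ denotes the Christoffel symbols of $\g$, then
\begin{equation}\label{gaussformula}
\pr_i\pr_j\iota+\mathbf\Gamma(\iota)(\pr_i\iota,\pr_j\iota)=\Gamma^l_{ij}(\gamma)\pr_l\iota-\kappa_{ij}\nu.
\end{equation}
The Gauss and Codazzi equations give
\begin{equation}\label{GC}
|\R|\les|\Ric_\gamma|+|\nab\kappa|+|\kappa|^2,\quad |\Ric_\gamma|\les|\R|+|\kappa|^2,\quad |\nab_i\kappa_{jl}-\nab_j\kappa_{il}|\les|\R|.
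\end{equation}

We quote four results.

\begin{theorem}[Domain of dependence property, \cite{CBG}, {\cite[Chapter 7]{HE}}]\label{thm:CBG}
Let $V$ be an open subset of a smooth initial data set $\Si$. Every globally hyperbolic development of $V$ embeds isometrically into the maximal development of $\Si$, by a map which is the inclusion on $V$.
\end{theorem}

\begin{theorem}[Extension of maximal data, \cite{Cz1}]\label{thm:ext}
Maximal data which are smooth on $\overline{B_2}$ and satisfy $\|(g,k)\|_{B_2}\le\de$ extend to smooth asymptotically flat maximal data on $\RRR^3$. The extension $(g-e,k)$ lies in the weighted spaces $H^{m+2}_{-1/2}\times H^{m+1}_{-3/2}$ for all $m$, with norm $O(\de)$ for $m=0$.
\end{theorem}

This is stated in \cite{Cz1} for $B_1$; our version follows by scaling.

\begin{theorem}[The bounded $L^2$-curvature theorem for small data, \cite{KRS}]\label{thm:KRS}
Consider maximal data on $\RRR^3$ in the above weighted spaces, with norm at most $\de$ for $m=0$. Their maximal development contains a smooth region $\MM=\bigcup_{|t|\le1}\Si_t$ foliated by asymptotically flat maximal hypersurfaces, with $\Si_0$ the initial one. Let $T$ be the unit normal and $n$ the lapse. Then, uniformly in $t$,
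\begin{gather}
\|\R\|_{L^2(\Si_t)}+\|\Ric\|_{L^2(\Si_t)}+\|k\|_{H^1(\Si_t)}\les\de,\qquad r_{vol}(\Si_t,1)\ge\tfrac14,\label{K1}\\
\|n-1\|_{L^\infty(\Si_t)}+\|\nab n\|_{L^\infty(\Si_t)}+\|\nab^2n\|_{L^3(\Si_t)}+\|Tn\|_{L^6(\Si_t)}\les\de,\label{K2}\\
\|k_i{}^j\nab_jk_{ab}\|_{L^2(\MM)}\les\de^2.\label{K3}
\end{gather}
\end{theorem}

Here \eqref{K1} is the small data theorem of \cite{KRS}, applied in both time directions; see also \cite[Theorem 3.12]{CG}. The other two bounds are established in its proof. There one works with the connection form $\mathbf A$ of a Coulomb frame, whose components include $n^{-1}\nab_in$ and $k_{ij}$ up to sign. The bounds \eqref{K2} are the lapse estimates of \cite{KRS} and \cite[Section 4]{Sz}. The bound \eqref{K3} is the bilinear estimate $\|A^j\pr_jA\|_{L^2(\MM)}\les\de^2$ of \cite{KRS}, for the components $k_{ij}$. Replacing frame derivatives by covariant ones produces a cubic term, which is bounded using $A\in L^\infty_tL^6$.

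We call such an $\MM$ a \emph{maximal slab of size $\de$}.

\begin{theorem}[Regular charts, \cite{Ya}, \cite{Cz2}]\label{thm:harm}
Assume {\rm(i)} or {\rm(ii)} of Theorem \ref{thm:main}, and let $\ep>0$. For some $r_0=c_0(\Lambda,v,\ep)\rho$ and $h\in[0,\infty]$, a neighbourhood of $p$ has a smooth chart onto $B_{r_0}\cap\{y^3\ge-h\}$, sending $p$ to $0$, in which
\[
\|g-e\|_{L^\infty}+r_0^{-1/2}\|\pr g\|_{L^2}+r_0^{1/2}\|\pr^2g\|_{L^2}\le\ep.
\]
In case {\rm(i)}, $h=\infty$.
\end{theorem}

Case (ii) is \cite{Cz2}, in the form of \cite[Theorem 4.1]{Cz3}. In case (i), a sufficiently small ball about $p$, rescaled to unit size, has volume at least $v$ and small curvature in $L^2$. Yang's theorem \cite{Ya}, in the form of \cite[Theorem 2.1]{DS}, then gives a chart of definite size with $g$ bounded in $H^2$. It remains to normalise $g(0)=e$ and shrink the radius.

\section{Estimates in maximal slabs}\label{sec:slabs}

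Let $\MM$ be a maximal slab of size $\de$. By \eqref{K1} and Theorem \ref{thm:harm}, each $\Si_t$ is covered by charts of a fixed size in which the metric is bounded in $H^2\subset W^{1,6}$. Hence the Sobolev embeddings and interior elliptic estimates hold on $\Si_t$ with uniform constants. Since $(1-\Delta)^{-1}$ is a contraction on every $L^q$, we also have
\begin{equation}\label{resolvent}
\|u\|_{W^{2,q}(\Si_t)}\les\|(1-\Delta)u\|_{L^q(\Si_t)},\qquad q=2,6.
\end{equation}

Let $E$ and $H$ be the electric and magnetic parts of $\R$, which are symmetric and trace-free, and let $\nab_T$ be the projection of $\D_T$ to $\Si_t$. The structure and Bianchi equations \cite{CK} give
\begin{gather}
\Div k=0,\quad H_{ij}=(\Curl k)_{ij}=\epsilon_i{}^{ab}\nab_ak_{bj},\quad \Ric=E+k^2,\quad\Delta n=n|k|^2,\label{S1}\\
\nab_Tk=E+O(|\nab^2n|+|k|^2),\qquad \nab_TE=-\Curl H+O\big((|k|+|\nab n|)|\R|\big).\label{S2}
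\end{gather}
We transport the coordinates $y$ of $\Si_0$ along $\pr_t=nT$ and denote $\pr_t$ by a dot. Then $\dot g=-2nk$, so the volume form of $\Si_t$ does not depend on $t$. Differentiating the Laplacian gives
\begin{equation}\label{comm}
\pr_t\Delta u=\Delta\dot u+\Div(2nk\nab u).
\end{equation}

\subsection{The standard chart}

\begin{proposition}\label{prop:chart}
There is a smooth chart $(t,x)$ from an open subset of $\MM$ onto $Q(1,4)$, with $x=y$ on $\Si_0$, in which
\[
\|\g-\eta\|_{W^{1,6}(Q(1,4))}\les\de.
\]
\end{proposition}

We call this the \emph{standard chart} of $\MM$.

\begin{proof}
Fix $\chi\in C^\infty_c(\RRR^3)$ equal to $1$ on $B_6$, and let $F^i=(1-\Delta_{g_0})(\chi y^i)$. Regard $F^i$ as independent of $t$, and define $x^i$ on $\Si_t$ by
\[
(1-\Delta)x^i=F^i.
\]
The slab is smooth and asymptotically flat, so $x^i$ is smooth in $(t,y)$. The $L^2$- and $L^6$-norms of $F^i$ on $\Si_t$ are constant in $t$ and bounded. By \eqref{resolvent}, $x$ is bounded in $W^{2,2}\cap W^{2,6}$, and $\nab x$ is bounded in $L^\infty$.

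{\bf Time derivatives.} By \eqref{comm} and $\Div k=0$,
\begin{align*}
(1-\Delta)\dot x&=2nk\cdot\nab^2x+2k(\nab n,\nab x),\\
(1-\Delta)\ddot x&=\nab_a\big(4nk^{ab}\nab_b\dot x+2\pr_t(nk^{ab})\nab_bx\big).
\end{align*}
The first right-hand side is $O(\de)$ in $L^2$, so $\|\dot x\|_{W^{2,2}}\les\de$. By \eqref{K1}, \eqref{K2} and \eqref{S2}, the vector field in the second is $O(\de)$ in $L^2$, so $\|\ddot x\|_{W^{1,2}}\les\de$. Therefore
\begin{equation}\label{xdot}
\|\dot x\|_{L^\infty(\Si_t)}+\|\nab\dot x\|_{L^6(\Si_t)}+\|\ddot x\|_{L^6(\Si_t)}\les\de.
\end{equation}

{\bf Space derivatives.} Let $w^{ij}=\nab x^i\cdot\nab x^j-\de^{ij}$ and $U_t=\Si_t\cap\{|y|<6\}$. On $U_t$ we have $|x-y|\les\de$ and $\Delta x=x-y+\Delta_{g_0}y$. Also $|\dot w|\les|k|+|\nab\dot x|$. As the volume form is constant, integration in $t$ gives
\[
\|\Delta x\|_{L^6(U_t)}+\|w\|_{L^6(U_t)}\les\de.
\]
Since $\nab x$ is bounded, geodesic balls of a small fixed radius about points with $|y|\le5$ lie in $U_t$. The function $w$ is bounded in $C^{1/2}$, so it is pointwise small on these balls. The identity
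\[
2\nab^2x^i(\nab x^j,\nab x^l)=\nab x^j\cdot\nab w^{il}+\nab x^l\cdot\nab w^{ij}-\nab x^i\cdot\nab w^{jl}
\]
then shows that $|\nab^2x|\les|\nab w|$ there. Bochner's formula becomes
\[
\Delta w=\Div\big(O(|\Delta x|)\big)+O\big(|\Delta x|^2+|\Ric|+|\nab^2x||\nab w|\big).
\]
We view the last term as a linear first order term, with coefficient bounded in $L^6$. Since $L^2\subset W^{-1,6}$, the interior $W^{1,6}$-estimate yields
\begin{equation}\label{xspace}
\|w\|_{L^\infty}+\|\nab^2x\|_{L^6}\les\de\qquad\text{on }\Si_t\cap\{|y|\le5\}.
\end{equation}

{\bf Conclusion.} On $\Si_t\cap\{|y|<5\}$, the map $x$ is a local diffeomorphism. Its Jacobian is positive by continuity in $t$, and $|x-y|\les\de$. By degree theory, each point of $B_4$ has exactly one preimage. Thus $(t,x)$ is a chart onto $Q(1,4)$.

In this chart $\g^{00}=-n^{-2}$, $\g^{0i}=-n^{-2}\dot x^i$ and $\g^{ij}=\de^{ij}+w^{ij}-n^{-2}\dot x^i\dot x^j$, so $|\g-\eta|\les\de$. The Christoffel symbols are, up to sign, the components of $\D^2t$ and $\D^2x$, and
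\[
|\D^2t|+|\D^2x|\les|k|+|\nab n|+|Tn|+|\nab^2x|+|\nab\dot x|+|\ddot x|.
\]
This is $O(\de)$ in $L^6$ by \eqref{K1}, \eqref{K2}, \eqref{xdot} and \eqref{xspace}.
\end{proof}

\subsection{The curvature on other hypersurfaces}

\begin{proposition}\label{prop:flux}
Let $B\subset B_3$ be a ball and let $0\le\chi\in C^\infty_c(B)$. In the standard chart, let $S_0$ and $S_1$ be smooth graphs $t=f_i(x)$ over $B$, with $|f_i|\le h<1$ and $|\pr f_i|\le1/4$. Assume that their second fundamental forms have $L^4$-norm at most $1$. Then, with a constant depending on $\chi$,
\[
\int_{S_1}\chi|\R|^2\les\int_{S_0}\chi|\R|^2+\de^3+h\de^2.
\]
\end{proposition}

\begin{proof}
{\bf Step 1: a corrected current.} Let $\mathcal Q$ be the Bel--Robinson tensor of $\R$ and let $P=\mathcal Q(\cdot,T,T,T)$. The tensor $\mathcal Q$ is divergence free. Moreover, $\mathcal Q_{ijTT}$ is a constant linear combination of $(E^2+H^2)_{ij}$ and $(|E|^2+|H|^2)g_{ij}$; see \cite[Chapter 7]{CK}. Since $\tr k=0$ and $\D_TT=n^{-1}\nab n$, there is a constant $c_1$ such that
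\begin{equation}\label{divP}
\mathbf{div}\,P=c_1\tr\big(k(E^2+H^2)\big)+O(|\nab n||\R|^2).
\end{equation}
Define the vector field
\[
Z=\tr(k^2E)\,T-\tfrac13\nab\tr(k^3).
\]
Write $\equiv$ for equality up to terms bounded by
\[
|k_i{}^j\nab_jk||\nab k|+|\nab n||\R|^2+|k||\R||\nab^2n|+|k|^2(|k|+|\nab n|)(|\R|+|\nab k|)+|k|^5.
\]
By \eqref{K1}--\eqref{K3} and H\"older's inequality, such terms are $O(\de^3)$ in $L^1(\MM)$.

From \eqref{S1} we get $\Delta k=-\Curl H+O(|\Ric||k|)$. Together with \eqref{S2}, this gives
\begin{align*}
T\tr(k^2E)&\equiv2\tr(kE^2)-\tr(k^2\Curl H),\\
\tfrac13\Delta\tr(k^3)&\equiv2\tr(k\nab_ak\nab^ak)-\tr(k^2\Curl H).
\end{align*}
Next we expand $\epsilon_{iab}\epsilon_{jcd}$ in Kronecker symbols. Using $\tr k=0$, we find in an orthonormal frame
\begin{align*}
k_{ij}H_{im}H_{jm}={}&-k_{ij}\nab_jk_{bm}\nab_ik_{bm}+k_{ij}\nab_ik_{am}\nab_ak_{jm}\\
&+k_{ij}\nab_jk_{bm}\nab_bk_{im}-k_{ij}\nab_ak_{jm}\nab_ak_{im}.
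\end{align*}
Each of the first three terms contains the factor estimated in \eqref{K3}. Hence $\tr(kH^2)\equiv-\tr(k\nab_ak\nab^ak)$. Finally, $\mathbf{div}\,T=0$, and $\mathbf{div}\,X=\Div X+n^{-1}X(n)$ for $X$ tangent to $\Si_t$. Combining these facts,
\[
\mathbf{div}\,Z\equiv2\tr\big(k(E^2+H^2)\big).
\]
By \eqref{divP}, the current $J=P-\frac{c_1}2Z$ therefore satisfies
\begin{equation}\label{divJ}
\|\mathbf{div}\,J\|_{L^1(\MM)}\les\de^3,\qquad \|J\|_{L^1(\Si_t)}\les\de^2.
\end{equation}

{\bf Step 2: traces.} Let $S$ be $S_0$ or $S_1$. We claim that over $\operatorname{supp}\chi$,
\begin{equation}\label{traces}
\|k\|_{L^4(S)}+\|\nab^2n\|_{L^2(S)}\les\de.
\end{equation}
Let $\zeta$ be a slightly larger cut-off and let $\phi\ge0$. The divergence theorem for $\zeta\phi T$ gives
\[
\int_S\zeta\phi\les\int_{\Si_0}\zeta\phi+\int_\MM|T(\zeta\phi)|.
\]
For $\phi=|k|^4$ we use \eqref{S2} and $\|k\|_{L^6(\Si_t)}\les\de$. For $\phi=|\nab^2n|^2$ it suffices, by \eqref{K2}, to show that $\nab_T\nab^2n$ is $O(\de)$ in $L^{3/2}_{loc}(\Si_t)$. By \eqref{comm} and the lapse equation,
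\[
\Delta\dot n=-\Div(2nk\nab n)+\dot n|k|^2+2n^2k\cdot\nab_Tk,
\]
which is $O(\de^2)$ in $L^{3/2}_{loc}$. As $\|\dot n\|_{L^6}\les\de$, the interior estimate shows that $\nab^2\dot n$ is $O(\de)$ in $L^{3/2}_{loc}$. The claim now follows from
\[
\nab_T\nab^2n=n^{-1}\nab^2\dot n+O\big(|k||\nab^2n|+|\nab n||\nab k|+|k||\nab n|^2\big).
\]

{\bf Step 3: boundary terms.} Write the unit normal of $S$ as $\nu=\alpha(T+V)$, with $V$ tangent to $\Si_t$ and $|V|\le1/2$. The projection of $T$ to $S$ is $T^\top=-\alpha^2(V+|V|^2T)$. We use this to express $V$ through $T^\top$ and $T$. With \eqref{S2} we obtain
\[
\g(Z,\nu)=\frac1{3\alpha}T^\top\tr(k^3)+O\big(|k|^2(|\R|+|\nab^2n|+|k|^2)\big).
\]
If $\kappa$ is the second fundamental form of $S$, then
\[
|\Div_S(\chi\alpha^{-1}T^\top)|\les1+|k|+|\kappa|.
\]
Integrating by parts on $S$ and using \eqref{traces}, we get
\[
\Big|\int_S\chi\,\g(Z,\nu)\Big|\les\de^3+\de^2\Big(\int_S\chi|\R|^2\Big)^{1/2}.
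\]
On the other hand, $\g(P,\nu)=\mathcal Q(\nu,T,T,T)$ is comparable to $|\R|^2$.

Now apply the divergence theorem to $\chi J$ between $S_0$ and $S_1$, counting with opposite signs the parts where $f_1>f_0$ and $f_1<f_0$. This region lies in $\{|t|\le h\}$, so by \eqref{divJ} the bulk integral is $O(\de^3+h\de^2)$. Young's inequality absorbs the contribution of $Z$ on $S_1$, and the proposition follows.
\end{proof}

\section{Almost flat charts}\label{sec:charts}

A smooth Lorentzian metric on a cylinder $\Omega$ is \emph{$\de$-flat} if $\|\g-\eta\|_{W^{1,6}(\Omega)}\le\de$. Recall that $W^{1,6}\subset C^{1/3}$ in dimension $4$. In this section the constants depend on the domains. Up to translation, only finitely many domains will be used.

\begin{lemma}[Transition maps]\label{lem:transition}
Let $u:U\to\Omega$ and $u':U'\to\Omega'$ be two $\de$-flat charts of a spacetime, onto cylinders, and let $\psi=u'\circ u^{-1}$. Let $K\subset\Omega\cap\Omega'$ be compact and convex with non-empty interior. Assume that $\psi$ is defined at some $X_0\in K$, and that
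\begin{equation}\label{firstorder}
|\psi(X_0)-X_0|+|D\psi(X_0)-I|\le\de.
\end{equation}
Then $\psi$ is defined on all of $K$, and $\|\psi-\id\|_{W^{2,6}(K)}\les\de$.
\end{lemma}

\begin{proof}
Let $K_s=X_0+s(K-X_0)$. Consider those $s\in(0,1]$ for which $\psi$ is defined on $K_s$ and $|D\psi-I|\le1/2$ there. All small $s$ have this property. For any such $s$, the transformation law
\[
\pr^2\psi=D\psi\cdot\mathbf\Gamma-\mathbf\Gamma'(\psi)(D\psi,D\psi)
\]
gives $\|\pr^2\psi\|_{L^6(K_s)}\les\de$. By Morrey's inequality, $\|\psi-\id\|_{C^1(K_s)}\les\de$ uniformly in $s$. In particular, $u^{-1}(K_s)$ stays in a fixed compact subset of $U'$. The set of these $s$ is therefore open and closed in $(0,1]$.
\end{proof}

\begin{remark}\label{rem:normal}
Suppose that a parametrised spacelike hypersurface is within $O(\de)$ of $\iota_0$ in $C^1$ in both charts. Then its unit normal is $e_0+O(\de)$ in both. Hence \eqref{firstorder} holds at its points, with $O(\de)$ in place of $\de$.
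\end{remark}

The next lemma gains a derivative by an elliptic choice of coordinates, in the spirit of \cite{DK} and, for Lorentzian metrics, \cite{RT}.

\begin{lemma}[Coordinates of class $H^2$]\label{lem:H2}
Let $Q'\Subset Q$ be cylinders, and let $\g$ be $\de$-flat on $Q$ with $\|\R\|_{L^2(Q)}\le\de$. There is a smooth change of coordinates $w$, with $\|w-\id\|_{W^{2,6}}\les\de$ and image containing $Q'$, after which
\begin{equation}\label{H2}
\|\g-\eta\|_{W^{1,6}(Q')}+\|\g-\eta\|_{H^2(Q')}\les\de.
\end{equation}
\end{lemma}

\begin{proof}
Choose a smooth convex domain $Q'\Subset\Omega\Subset Q$. For $\alpha=0,\dots,3$, solve
\[
\sum_{\mu=0}^3\big(\pr_\mu^2w^\alpha-\mathbf\Gamma^\lambda_{\mu\mu}\pr_\lambda w^\alpha\big)=0\ \text{ in }\Omega,\qquad w^\alpha=X^\alpha\ \text{ on }\pr\Omega,
\]
where $X^\alpha$ are the given coordinates. This is a small perturbation of the Euclidean Dirichlet problem in $W^{2,6}$. Its solution is smooth and satisfies $\|w-\id\|_{W^{2,6}(\Omega)}\les\de$.

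The Hessian $G=\D^2w^\alpha$ is symmetric, has vanishing Euclidean trace, and is $O(\de)$ in $L^6$. By the Ricci identity,
\[
\pr_\lambda G_{\mu\nu}-\pr_\mu G_{\lambda\nu}=O(|\R|+|\mathbf\Gamma||G|),
\]
which is $O(\de)$ in $L^2$. Taking the Euclidean trace in $\mu,\nu$ bounds $\sum_\mu\pr_\mu G_{\lambda\mu}$ in the same way. The interior div-curl estimate now shows that $G$ is $O(\de)$ in $H^1$ away from $\pr\Omega$. The new Christoffel symbols are the components of $-G$ in the frame $(Dw)^{-1}$, which is bounded in $W^{1,6}$. This proves \eqref{H2}.
\end{proof}

We record two consequences of \eqref{H2}. The fundamental theorem of calculus in $t$ gives
\[
\big\|\sup_t|\phi|\big\|^4_{L^4_x}\les\|\phi\|_{L^4}^4+\|\phi\|_{L^6}^3\|\pr_t\phi\|_{L^2}.
\]
Hence \eqref{H2} implies
\begin{equation}\label{maxfn}
\big\|\sup_t|\pr\g|\big\|_{L^4_x}\les\de.
\end{equation}
Next, let $\iota:B_b\to Q'$ be within $O(\de)$ of $\iota_0$ in $C^1$, and let it induce data with $\|(g,k)\|_{B_b}\les\de$. Then \eqref{gaussformula} and \eqref{maxfn} give
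\begin{equation}\label{iota}
\|\pr^2\iota\|_{L^4(B_b)}\les\de.
\end{equation}

\section{The theorem for small data on $B(0,1)$}\label{sec:small}

\begin{definition}
Smooth data $(g,k)$ are \emph{$\de$-regular} if their restriction to $B_1$ is induced by an embedding $\iota$ into a maximal slab of size $\de$, with $\|\iota-\iota_0\|_{C^1(B_1)}\le\de$ in the standard chart.
\end{definition}

This section is devoted to the following result.

\begin{theorem}\label{thm:small}
There are universal constants $\ep_0,M>0$ with the following property. If $(g,k)$ are smooth initial data on $B_1$ with $\|(g,k)\|_{B_1}\le\ep\le\ep_0$, then $(g,k)_{0,1/64}$ is $M\ep$-regular.
\end{theorem}

Fix $\tau=1/100$. The induction passes through the following intermediate object.

\begin{definition}
An \emph{$(A,\ep,\de)$-collar} of $(g,k)$ is a smooth vacuum metric $\g$ on $Q(\tau,6)$, together with an embedding $\iota:B_5\to Q(\tau,6)$ inducing $(g,k)$, such that the following hold.
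\begin{enumerate}
\item[(C1)] $\|\g-\eta\|_{W^{1,6}}+\|\g-\eta\|_{H^2}+\|\iota-\iota_0\|_{C^1}\le A\de$.
\item[(C2)] Let $f\in C^\infty(B_4)$ satisfy $\|f\|_{C^1}\le\de^{1/2}$, and let $S_f=\{\iota(y)+f(y)e_0: y\in B_4\}$. If the second fundamental form of $S_f$ has $L^4$-norm at most $1$, then
\[
\|\R\|_{L^2(S_f\cap\{|y|<3\})}\le A(\ep+\de^{5/4}).
\]
\end{enumerate}
\end{definition}

In the next two propositions, $(g,k)$ are smooth data on $B_{10}$ with $\|(g,k)\|_{B_{10}}\le\ep\le\de$.

\begin{proposition}\label{prop:collar}
If $(g,k)_{p,1/2}$ is $\de$-regular for every $p\in B_8$, then $(g,k)$ has an $(A,\ep,\de)$-collar, where $A$ is universal.
\end{proposition}

\begin{proposition}\label{prop:disc}
If $(g,k)$ has an $(A,\ep,\de)$-collar and $\de$ is small in terms of $A$, then $(g,k)$ is $C_A(\ep+\de^{11/10})$-regular.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:small}]
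By \eqref{scaling}, all rescaled data below have norm at most $\ep_1=C\ep$ on $B_{10}$. Fix $A$ as in Proposition \ref{prop:collar}. We may assume that $A$ is larger than any given universal constant, and that $C_A\ge1$. Let $\de=2C_A\ep_1$, and take $\ep_0$ so small that $C_A(\ep_1+\de^{11/10})\le\de$. We claim that
\[
(g,k)_{p,r}\ \text{ is $\de$-regular for all dyadic $r\le1/64$ and all }|p|\le\tfrac12-20r.
\]
By Proposition \ref{prop:disc}, it suffices to find an $(A,\ep_1,\de)$-collar for $(g,k)_{p,r}$.

For very small $r$, use Gaussian normal coordinates for the smooth development near $\overline{B_{3/4}}$. After rescaling at $(p,r)$, the metric is $\eta+O(\ep)+o(1)$ in $C^2(Q(\tau,6))$, and the curvature is $o(1)$ pointwise, uniformly in $p$ as $r\to0$. This is a collar with $\iota=\iota_0$. How small $r$ must be depends on higher norms of the data, but this affects only the number of induction steps.

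Suppose that the claim holds for $r/2$. If $|p|\le\frac12-20r$ and $p'\in B_8$, then $|p+rp'|\le\frac12-10r$. So Proposition \ref{prop:collar} provides a collar for $(g,k)_{p,r}$. The claim follows, and the theorem is the case $p=0$, $r=1/64$.
\end{proof}

\subsection{Construction of the collar}

\begin{proof}[Proof of Proposition \ref{prop:collar}]
Choose finitely many $p_a\in B_8$ such that the balls $B(p_a,1/100)$ cover $\overline{B_8}$. Choose smooth $\chi_a\ge0$, positive exactly on $B(p_a,1/50)$, with $\sum\chi_a=1$ on $B_8$. We regard $\chi_a$ as a function on $\RRR^4$ independent of time.

{\bf Step 1: local charts.} Scale the maximal slab of $(g,k)_{p_a,1/2}$ back to the original size, and let $u_a=(0,p_a)+\frac12(t,x)$, where $(t,x)$ is its standard chart. This chart is $O(\de)$-flat, so its light cones are close to those of $\eta$. Consequently the cylinder
\[
\Omega_a=(0,p_a)+Q(1/5,1/5)
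\]
lies in the domain of dependence of $B(p_a,1/2)$. By Theorem \ref{thm:CBG}, we may regard $u_a:U_a\to\Omega_a$ as a chart of the maximal development $\MM_*$ of $(B_{10},g,k)$. On the initial hypersurface, $u_a=\iota_0+O(\de)$ in $C^1$.

Suppose that $|p_a-p_b|\le1/25$, and let $K_b=(0,p_b)+\overline{Q(1/10,1/10)}$. By Remark \ref{rem:normal} at the point $p_b$ and Lemma \ref{lem:transition},
\[
u_a\circ u_b^{-1}=\id+\varphi_{ab}\ \text{ on }K_b,\qquad\|\varphi_{ab}\|_{W^{2,6}(K_b)}\les\de.
\]

{\bf Step 2: patching.} For $X\in Q(1/50,7)$ we define $\Phi(X)\in\MM_*$ by the equation
\[
\sum_a\chi_a(X)\,u_a(\Phi(X))=X.
\]
More precisely, choose $b$ with $\chi_b(X)>0$ and set $\Phi(X)=u_b^{-1}(Y)$, where $Y=Y_b(X)$ is the unique solution within distance $1/50$ of $X$ of
\[
Y=X-\sum_a\chi_a(X)\varphi_{ab}(Y).
\]
This solution exists by the contraction principle, and $Y=X+O(\de)$. By uniqueness, $\Phi(X)$ does not depend on $b$. The map $Y_b$ is smooth, and differentiating its equation twice gives $\|Y_b-\id\|_{W^{2,6}}\les\de$.

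Thus $\Phi$ is a local diffeomorphism; we do not need it to be injective. The pull-back $\g$ of the metric of $\MM_*$ is an $O(\de)$-flat vacuum metric on $Q(1/50,7)$. By \eqref{K1}, $\|\R\|_{L^2}\les\de$.

For $y\in B_6$, let $\iota(y)$ be the solution of $X=\sum_a\chi_a(X)u_a(y)$ near $(0,y)$. Then $\Phi(\iota(y))=y$, so $\iota$ induces $(g,k)$. Also $\iota=\iota_0+O(\de)$ in $C^1$. We now change coordinates by Lemma \ref{lem:H2}, with $Q'=Q(\tau,6)$. This gives (C1).

{\bf Step 3: proof of (C2).} Over $B(p_b,1/50)$, the collar is mapped isometrically into the $b$-th slab by $Y_b\circ w^{-1}$, which is within $O(\de)$ of the identity in $C^1$. Over a slightly smaller ball, $S_f$ and $S_0=\iota(B_4)$ therefore become graphs in the standard chart, of height and slope $O(\de^{1/2})$. By \eqref{GC}, $\|\R\|_{L^2(S_0)}\les\ep$. Proposition \ref{prop:flux}, with $h\les\de^{1/2}$, gives
\[
\int_{S_f\cap\{|y-p_b|<1/100\}}|\R|^2\les\ep^2+\de^{5/2}.
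\]
Summing over those $b$ for which $B(p_b,1/100)$ meets $B_3$ proves (C2).
\end{proof}

\subsection{The maximal disc}

\begin{proof}[Proof of Proposition \ref{prop:disc}]
The constants in this proof depend on $A$. Let
\[
\sigma=\ep+\de^{11/10},\qquad q=10/3.
\]

{\bf Step 1: straightening the initial hypersurface.} Let $\Psi(s,y)=\iota(y)+se_0$ on $Q(\tau/2,5)$, and let $\tilde\g=\Psi^*\g$. Then $\{s=0\}$ carries the data $(g,k)$, and $|\tilde\g-\eta|\les\de$. Moreover,
\[
|\pr\tilde\g|\les|\pr\g|\circ\Psi+|\pr^2\iota|,\qquad|\pr_s\pr\tilde\g|\les|\pr^2\g|\circ\Psi+(|\pr\g|\circ\Psi)\,|\pr^2\iota|.
\]
Let $m(y)=\sup_s|\pr\tilde\g(s,y)|$. By (C1), \eqref{maxfn} and \eqref{iota},
\begin{equation}\label{m}
\|m\|_{L^4(B_5)}+\|\pr_s\pr\tilde\g\|_{L^2(Q(\tau/2,5))}\les\de.
\end{equation}

{\bf Step 2: existence of the disc.} The graph $s=f(y)$, which is $S_f$, has tangent vectors $X_i=\pr_i+\pr_if\,\pr_s$. Its metric and second fundamental form are
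\begin{gather*}
\gamma_{ij}[f]=\tilde\g(X_i,X_j),\qquad\kappa_{ij}=-\lambda\big(\pr_i\pr_jf+b_{ij}[f]\big),\\
b_{ij}[f]=\big(\tilde{\mathbf\Gamma}^0_{\mu\nu}-\pr_lf\,\tilde{\mathbf\Gamma}^l_{\mu\nu}\big)X_i^\mu X_j^\nu.
\end{gather*}
Here the coefficients are evaluated at $(f(y),y)$, and $\lambda=|d(s-f)|_{\tilde\g}^{-1}$ is close to $1$ when $\pr f$ is small.

Let $\mathcal K$ be the set of $f\in W^{2,4}(B_4)$ with $f=0$ on $\pr B_4$ and $\|f\|_{W^{2,4}}\le C_1\de$. It is convex and compact in $C^1(\overline{B_4})$. For $f\in\mathcal K$ and $C_1\de$ small, $\gamma[f]$ is uniformly close to $e$ and $|b[f]|\les m$, with a constant independent of $C_1$. The linear problem
\[
\gamma^{ij}[f]\,\pr_i\pr_j\hat f=-\gamma^{ij}[f]\,b_{ij}[f],\qquad\hat f|_{\pr B_4}=0,
\]
thus has a unique solution in $W^{2,4}$, and $\|\hat f\|_{W^{2,4}}\les\de$ by \eqref{m}. If $C_1$ is a large enough constant, $f\mapsto\hat f$ maps $\mathcal K$ to itself. This map is continuous in $C^1$, because $\tilde\g$ is smooth. Schauder's theorem gives a fixed point $f$, which is smooth by elliptic regularity. The hypersurface $S=S_f$ is maximal, and
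\begin{equation}\label{crude}
\|f\|_{W^{2,4}(B_4)}+\|\gamma-e\|_{W^{1,4}(B_4)}+\|\kappa\|_{L^4(B_4)}\les\de.
\end{equation}
In particular, (C2) applies and gives
\begin{equation}\label{RS}
\|\R\|_{L^2(S\cap\{|y|<3\})}\les\sigma.
\end{equation}

{\bf Step 3: improved bounds.} Let $\omega(y)=|\pr\tilde\g(f(y),y)-\pr\tilde\g(0,y)|$. Since $|f|\les\de$, the Cauchy--Schwarz inequality in $s$ and \eqref{m} give $\|\omega\|_{L^2}\les\de^{3/2}$. Also $\|\omega\|_{L^4}\les\de$. By interpolation,
\[
\|\omega\|_{L^q}\les(\de^{3/2})^{1/5}\de^{4/5}=\de^{11/10}.
\]
At $s=0$ we have $\tilde\g_{ij}=g_{ij}$ and $|\tilde{\mathbf\Gamma}^0_{ij}|\les|k|$. Therefore
\begin{gather*}
|b[f]|\les|k|+\omega+\de m,\qquad|\gamma-g|\les\de m+\de^2,\\
|\pr\gamma|\les|\pr g|+\omega+\de m+\de|\pr^2f|.
\end{gather*}
We apply the $W^{2,q}$-estimate to the equation for $f$ and obtain
\begin{equation}\label{fine}
\|f\|_{W^{2,q}(B_4)}+\|\gamma-e\|_{W^{1,q}(B_4)}+\|\kappa\|_{L^q(B_4)}\les\sigma.
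\end{equation}
As $q>3$, it follows that $\|f\|_{C^1}\les\sigma$.

{\bf Step 4: the data on the disc.} Let $z$ solve $\Delta_\gamma z=0$ in $B_3$, with $z=y$ on $\pr B_3$. By \eqref{crude} and \eqref{fine},
\[
\|z-y\|_{W^{2,4}}\les\de,\qquad\|z-y\|_{C^1}\les\|z-y\|_{W^{2,q}}\les\sigma.
\]
So $z$ is a smooth chart of $S$ whose image contains $B_{5/2}$. The bounds for $\gamma$ and $\kappa$ in \eqref{crude} and \eqref{fine} remain true in this chart. The chart is harmonic and $\Div\kappa=0$, so \eqref{GC} gives
\begin{align*}
|\gamma^{ab}\pr_a\pr_b\gamma_{ij}|&\les|\R|+|\kappa|^2+|\pr\gamma|^2,\\
|\gamma^{ij}\pr_i\kappa_{jl}|+|\pr_i\kappa_{jl}-\pr_j\kappa_{il}|&\les|\R|+|\pr\gamma||\kappa|.
\end{align*}
By \eqref{crude} and \eqref{RS}, the right-hand sides are $O(\sigma)$ in $L^2$. Since $\gamma$ is uniformly close to $e$, the interior elliptic estimates and \eqref{fine} yield
\[
\|(\gamma,\kappa)\|_{B_2}\les\sigma\qquad\text{in the chart }z.
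\]
These data are maximal. By Theorems \ref{thm:ext} and \ref{thm:KRS}, they form part of the initial hypersurface of a maximal slab $\MM'$ of size $O(\sigma)$.

{\bf Step 5: return to the initial hypersurface.} We go back to the coordinates of the collar. The disc $S'=\{|z|<2\}$ is part of a graph of small slope, so it is acausal in $Q(\tau,3)$. Its domain of dependence in $Q(\tau,3)$ is a globally hyperbolic development of $S'$, and it contains $Q(\tau,7/4)$. By Theorem \ref{thm:CBG}, this cylinder embeds into the maximal development which contains $\MM'$.

Let $\psi$ be the transition map from this cylinder to the standard chart of $\MM'$. Both charts are $O(\de)$-flat, since $\sigma\les\de$. By construction,
\begin{equation}\label{psiS}
\psi\big(\iota(y)+f(y)e_0\big)=(0,z(y)).
\end{equation}
By Remark \ref{rem:normal} and Lemma \ref{lem:transition}, $\psi$ is defined on $K=\overline{Q(\tau/2,3/2)}$, and $\|\psi-\id\|_{W^{2,6}(K)}\les\de$. In particular, $D\psi$ has $C^{1/3}$-seminorm $O(\de)$.

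The embedding $\iota'=\psi\circ\iota:B_1\to\MM'$ induces $(g,k)$. Comparing it and its derivative with \eqref{psiS}, we find
\[
\|\iota'-\iota_0\|_{C^1(B_1)}\les\|z-y\|_{C^1}+\|f\|_{C^1}+\de\|f\|_{L^\infty}^{1/3}\les\sigma+\de^{4/3}\les\sigma.
\]
Hence $(g,k)$ is $O(\sigma)$-regular.
\end{proof}

\section{Correction of the constraint equations}\label{sec:constraints}

One lemma serves both to extend data across a boundary and to approximate rough data by smooth data. It uses solution operators with conic support, which are due to Mao and Tao \cite{MT}; see also \cite{MOT}. For $U=(g-e,k)$, let $\CC(U)$ denote the left-hand side of \eqref{constraints}. Near $0$, this is a smooth map from $H^2\times H^1(B_2)$ to $L^2(B_2)$.

\begin{lemma}\label{lem:correct}
Let $U\in C_c^\infty(\RRR^3)$ be sufficiently small in $H^2\times H^1$. There is a smooth $W$ such that
\[
\CC(U+W)=0\ \text{ on }B_1,\qquad\|W\|_{H^2\times H^1(B_2)}\les\|\CC(U)\|_{L^2(B_2)}.
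\]
If $\CC(U)=0$ on $B_2\cap\{y^3>-h\}$ for some $h$, then $W=0$ on $\{y^3>-h\}$.
\end{lemma}

\begin{proof}
The linearisation of $\CC$ at $0$ sends $(\dot g,\dot k)$ to $(\pr_i\pr_j\xi^{ij},\pr_i\pi^{ij})$, where $\xi=\dot g-e\tr\dot g$ and $\pi=\dot k-e\tr\dot k$. This change of unknowns is invertible. For a unit vector $\theta$, let $I_\theta\phi(y)=\int_0^\infty\phi(y-s\theta)\,ds$, so that $\theta\cdot\pr I_\theta\phi=\phi$. Given a compactly supported pair $F=(F^0,F^j)$, set
\[
\xi^{ij}=\theta^i\theta^jI_\theta^2F^0,\qquad\pi^{ij}=\theta^iI_\theta F^j+\theta^jI_\theta F^i-\theta^i\theta^jI_\theta^2\pr_lF^l.
\]
Then $\pr_i\pr_j\xi^{ij}=F^0$ and $\pr_i\pi^{ij}=F^j$.

Average over $\theta$ against a smooth probability density supported in $\{\theta^3<0\}$. This gives a right inverse $\mathcal S$ of $D\CC(0)$. It is a convolution with kernels that are smooth away from $0$, homogeneous of degrees $-1$ and $-2$, and supported in $\{y^3\le0\}$. By Calder\'on--Zygmund theory, $\mathcal S$ maps $L^2(B_2)$ boundedly to $H^2\times H^1(B_2)$.

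Fix $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, and consider the equation
\begin{equation}\label{fixed}
F=\chi\big(F-\CC(U+\mathcal SF)\big).
\end{equation}
The derivative of the right-hand side in $F$ is $\chi\big(D\CC(0)-D\CC(U+\mathcal SF)\big)\mathcal S$, which is small on a small ball of $L^2(B_2)$. So \eqref{fixed} has a unique small solution, and $\|F\|_{L^2}\les\|\CC(U)\|_{L^2(B_2)}$. Let $W=\mathcal SF$. Then $\CC(U+W)=0$ on $B_1$. Under the last hypothesis of the lemma, the iteration preserves the functions that vanish on $\{y^3>-h\}$, which gives the support property.

For small $a\in\RRR^3$, the translate $F(\cdot+a)$ solves \eqref{fixed} with $\chi$ and $U$ replaced by their translates. By the implicit function theorem, $a\mapsto F(\cdot+a)$ is smooth with values in $L^2$. Hence $F$ and $W$ are smooth.
\end{proof}

\section{The conclusion of the proofs of Theorems \ref{thm:main} and \ref{thm:rough}}\label{sec:conclusion}

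\begin{proof}[Proof of Theorem \ref{thm:main}]
Rescaling $\rho$ to $1$ does not increase the norms in (i), so we may assume $\rho=1$. Fix a small universal $\ep$ and take the chart of Theorem \ref{thm:harm}. Since $\pr k=\nab k+O(|\pr g||k|)$, the tensor $k$ is bounded in $H^1\subset L^6$ in this chart, in terms of $\Lambda$ and $v$. Hence for some $r_1=r_1(\Lambda,v)>0$,
\[
\|(g,k)_{0,r_1}\|_\Omega\les\ep,\qquad\Omega=B_3\cap\{y^3\ge-h/r_1\}.
\]
The convex sets $\Omega$ are uniformly Lipschitz. Stein's extension operator \cite{St} and a cut-off give $U\in C^\infty_c(\RRR^3)$, of norm $O(\ep)$, which represents the rescaled data on $\Omega\cap B_2$. By Lemma \ref{lem:correct}, there are smooth initial data on $B_1$, of norm $O(\ep)$, which agree with the rescaled data on $\Omega\cap B_1$.

We apply Theorem \ref{thm:small} to them. It shows that the data on the coordinate ball of radius $r_1/64$ embed into a maximal slab of size $O(\ep)$, scaled by the factor $r_1/64$. Let $r=r_1/192$. For small $\ep$, the bounds on $\Si_t$ follow from \eqref{K1}.

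In the units of the slab, $B_g(p,r)$ lies in $B_{1/2}$. The light cones in the standard chart are within $O(\ep)$ of those of $\eta$, and the embedding is within $O(\ep)$ of $\iota_0$. So the domain of dependence of $B_g(p,r)$ lies in the compact set $\{|t|\le3/4,\ |x|\le3/5\}$. In case (i), it contains the vertical segments of coordinate length $1/4$ above and below $p$. In the original units, these have length more than $r/2$. By Theorem \ref{thm:CBG}, they belong to the maximal development of $\Si$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rough}]
After an affine change of coordinates and a rescaling, we may assume that the point is $0$ and that $\|(g,k)\|_{B_3}\le\ep$. Cut off $(g-e,k)$ outside $B_{5/2}$ and mollify it. The resulting $U_j$ satisfy $\CC(U_j)\to0$ in $L^2(B_2)$. Lemma \ref{lem:correct} gives smooth initial data $(g_j,k_j)$ on $B_1$ which converge to $(g,k)$ in $H^2\times H^1$.

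By Theorem \ref{thm:small}, the data $(g_j,k_j)_{0,1/64}$ are $O(\ep)$-regular. Apply Lemma \ref{lem:H2} to the standard charts, with $Q'=Q(3/4,3)$, and restrict to $Q=Q(1/2,2)$. We obtain vacuum metrics $\g_j=\eta+O(\ep)$ in $H^2\cap W^{1,6}(Q)$, and embeddings $\iota_j:B_1\to Q$. By \eqref{iota}, $\iota_j=\iota_0+O(\ep)$ in $W^{2,4}$. By \eqref{maxfn}, the new time slices have second fundamental form $O(\ep)$ in $L^4$. Proposition \ref{prop:flux}, with $S_0\subset\Si_0$, then bounds $\R(\g_j)$ in $L^\infty_tL^2_x(Q)$.

Along a subsequence, $\g_j\to\g$ weakly in $H^2\cap W^{1,6}$, and strongly in $C^0\cap W^{1,4}$. Likewise, $\iota_j\to\iota$ weakly in $W^{2,4}$ and strongly in $C^1$. The curvature tensor is linear in $\pr^2\g$ and quadratic in $\pr\g$, with coefficients continuous in $\g$. So it converges weakly in $L^2(Q)$. Thus $\mathbf{Ric}(\g)=0$ and $\R(\g)\in L^\infty_tL^2_x$.

Uniform convergence shows that $\iota$ induces the rescaled metric $g$. For the second fundamental form, we use the trace inequality
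\[
\|\phi\circ\iota_j\|^2_{L^2(B_1)}\les\|\phi\|_{L^2(Q)}\|\phi\|_{H^1(Q)},
\]
which is uniform in $j$. Applied to $\mathbf\Gamma_j-\mathbf\Gamma$, and to the difference between $\mathbf\Gamma$ and a smooth approximation of it, this gives $\mathbf\Gamma_j\circ\iota_j\to\mathbf\Gamma\circ\iota$ in $L^2(B_1)$. We can therefore pass to the weak limit in \eqref{gaussformula}, which shows that $\iota$ induces the rescaled $k$. Undoing the rescaling completes the proof.
\end{proof}

\end{document}
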